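# Sharp energy estimates for stable solutions of fractional Allen–Cahn equations in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Allen–Cahn type equations in $\mathbb R^n$ driven by a fractional Laplacian $(-\Delta)^s$ with $s>1/2$, or by a finite sum of such operators. We prove, in every dimension, that each stable entire solution has energy at most $CR^{n-1}$ in every ball of radius $R\ge1$. The constant does not depend on the solution. We deduce that the blow-downs of the interface are stable minimal cones, smooth outside a set of dimension at most $n-8$.

## 1. Introduction

This paper is about the size of the interface of a stable phase transition with nonlocal diffusion. The equation is
$$Lu+W'(u)=0\ \text{ in }\mathbb R^n,\qquad L=\sum_{i=1}^J\mu_i(-\Delta)^{s_i},\tag{1.1}$$
where $\mu_i>0$ and $1/2<s_1<\dots<s_J<1$. The potential $W$ is smooth and even, with $W(1)=W'(1)=0$, $W''(1)>0>W''(0)$ and $W'<0$ in $(0,1)$. Solutions take values in $[-1,1]$. The model case is $(-\Delta)^su=u-u^3$.

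Write $Lu(x)=\mathrm{PV}\int(u(x)-u(y))K(x-y)\,dy$. The energy in $\Omega$ is
$$\mathcal E(u,\Omega)=\frac14\iint_{\{x\in\Omega\text{ or }y\in\Omega\}}(u(x)-u(y))^2K(x-y)+\int_\Omega W(u).$$
A solution is *stable* if, for all compactly supported Lipschitz $\xi$,
$$Q_u(\xi):=\frac12\iint(\xi(x)-\xi(y))^2K(x-y)+\int W''(u)\xi^2\ge0 .$$

**Theorem 1.1.** *Let $n\ge2$ and let $u$ be a stable solution of (1.1). Then, for all $x_0\in\mathbb R^n$ and $R\ge1$,*
$$\int_{B_R(x_0)}|\nabla u|+\mathcal E(u,B_R(x_0))\le CR^{n-1},$$
*where $C$ depends only on $n$, $L$ and $W$.*

One-dimensional solutions show that the exponent is optimal. Solutions with $u_{x_n}>0$ are stable, so the theorem covers them with no assumption on their limits.

Cabré and Serra [CS] proved this energy bound for monotone solutions with limits $\pm1$, as the key step towards 1-D symmetry. For one fractional Laplacian it was known for minimizers [CC, SV]. These proofs use comparison or sliding, which stability does not provide.

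For stable solutions and $s<1/2$, the sharp estimates are due to Cabré, Cinti and Serra [CCS] and to Gui and Li [GL]. For $s=1/2$, Figalli and Serra [FS] obtained them up to a logarithm. For $s>1/2$ the bounds of [GL] lose a power of $R$.

For the classical Laplacian, stable solutions were recently classified for $n=3$ [CF+, LL+] and for $n\le7$ [O], and Long and Zou [LZ] proved Euclidean energy growth for $n\le9$. Theorem 1.1 has no restriction on $n$, and its proof uses no classification theorem. We do not treat the endpoint cases $s_1=1/2$ and $s_J=1$.

The estimate determines the behavior of stable solutions at infinity.

**Theorem 1.2.** *Let $u$ be a nonconstant stable solution of (1.1), and let $R_j\to\infty$. Along a subsequence, the sets $R_j^{-1}\{u=0\}$ converge locally in Hausdorff distance to a cone. This cone is a smooth embedded stable minimal hypersurface outside a closed set of dimension at most $n-8$, which is empty if $n\le7$.*

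The proof has two parts. The first shows that the curvature of the interface is of size $1/R$ in $B_R$ in the $L^4$ sense, on average over an arbitrary number of sheets. It combines the two-point function of Andrews [An] and Brendle [Br] with the argument of Schoen, Simon and Yau [SSY]. A penalized reach and a fourth curvature moment are used for the local equation in [O]. The interaction between sheets is of the kind studied for nonlocal minimal surfaces in [CDSV, DSTV].

The second part contains the main new idea. We follow *stacks* of $k+1$ sheets crossing a common line. The force that opens a stack is smaller, by a power of $k$, than the potential that the stack contributes to the stability inequality. Hence, for $k$ large, a negative power of its width is almost subharmonic. A mean value inequality then rules out thin stacks.

Section 2 describes the interface where it is regular. Section 3 derives the first consequences of stability, and Section 4 transfers the stability inequality to the interface. Section 5 contains the curvature estimates and Section 6 the analysis of stacks. The theorems are proved in Section 7.

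## 2. Regularity

We set
$$\alpha=2s_1\in(1,2),\qquad \beta=\frac2{1+\alpha}\in\Big(\frac23,1\Big),\qquad m=n-1,\qquad p=\nabla u,\qquad\Sigma=\{u=0\}.$$
Adding dummy variables preserves stability, so we assume $m\ge5$. We normalize the equation so that $K\ge K_\infty:=|z|^{-n-\alpha}$ and $K/K_\infty\to1$ at infinity. All solutions below are stable. Constants depend only on $n,L,W$ unless indicated. In double integrals, a tilde denotes evaluation at the second point, and $z=\tilde x-x$.

Let $\varpi=(1+|x|)^{-n-\alpha}$, and let $G$ be the kernel of $(L+c)^{-1}$ for a fixed $c>0$. The heat kernel of $L$ is a convolution of stable heat kernels. Hence $G$ and $\nabla G$ are integrable and $O(\varpi)$ for $|x|\ge1$, and some convolution power of $G$ is comparable to $\varpi$. Iterating $w=G*(L+c)w$ shows that a bounded $w$ with $|Lw|\le C(|w|+\delta)$ satisfies
$$|w|+|\nabla w|\le C(\varpi*|w|+\delta),\qquad\text{and}\qquad \varpi*w\le C(w+\delta)\ \text{ if }w\ge0.\tag{2.1}$$
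In particular, all derivatives of $u$ are bounded, and stable solutions form a compact family in $C^\infty_{\rm loc}$. Put $\mathcal T=\{W''(u)\le W''(1)/2\}$. For bounded $v\geq0$, the maximum principle gives
$$(L+W''(u))v\le0\quad\Longrightarrow\quad v\le C\,G*(v1_{\mathcal T}).\tag{2.2}$$

Let $g$ be the increasing one-dimensional solution with $g(0)=0$ and limits $\pm1$. It exists by [CS, Section 3] and is unique by the sliding method. By (2.1) and (2.2), $g'\simeq(1+|t|)^{-1-\alpha}$. Since the constant $0$ is unstable, we have two facts.

(i) If $u\ge0$ then $u\equiv1$. Indeed, a limit of translates attains the infimum and is therefore constant.

(ii) If $p=|p|e$ for a fixed unit vector $e$, then $u\equiv\pm1$ or $u=g(e\cdot x-c)$.

By (i), $\mathcal T$ is within bounded distance of $\Sigma$. Away from $\Sigma$ we have
$$|D^j(u-\operatorname{sgn}u)|\le C_j\operatorname{dist}(x,\Sigma)^{-\alpha-j}.\tag{2.3}$$
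To see this, note that $|Lv+c(x)v|\le\delta$ in $B_\ell$, with $c(x)\ge W''(1)/2$, implies $|v|\le C\delta+C\ell^{-\alpha}\|v\|_\infty$ in $B_{\ell/2}$. Apply this finitely many times to $D^j(\chi(u-\operatorname{sgn}u))$, with shrinking cutoffs $\chi$ at scale $\ell$, and use induction on $j$.

The next lemma is a version of one of Savin [Sa, Section 4].

**Lemma 2.1.** *If $\ell$ is large and $B_\ell\subset\{u>0\}$, then $u\ge g(\ell-|x|)-C/\ell$ in $\mathbb R^n$. If moreover $y\in\Sigma\cap\partial B_\ell$, then $\|u-g(\ell-|x|)\|_{C^2(B_T(y))}\le C_T/\ell$ for each fixed $T$.*

*Proof.* Let $\Gamma_\tau=g(\tau-|x|)$, with $|x|$ smoothed in $B_{\tau/2}$. For $|x|\ge\tau/2$ and $t\le c\tau$, the difference between $\Gamma_\tau$ and the planar layer tangent to it at $x$ has $L^1(B_t(x))$ norm at most $C\min\{t^{n+2},t^{n+1}\}/\tau$. Since $\alpha>1$, it follows that $L\Gamma_\tau+W'(\Gamma_\tau)=O(1/\tau)$ in $C^1(\mathbb R^n)$.

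Fix $C_1$ large and then $\tau_0$ large. For $\ell$ large, (i) gives $u>\Gamma_{\tau_0}-C_1/\tau_0$. Increase $\tau$ until $w=u-\Gamma_\tau+C_1/\tau$ first vanishes at some point. There $Lw\le0$, so $\Gamma_\tau$ cannot be close to $\pm1$. The point is thus within bounded distance of $\partial B_\tau$.

By (2.1), $w\le C/\tau$ nearby, so $u$ takes negative values in $B_{\tau+C/\tau}$. Hence $\tau\ge\ell-C/\ell$, which proves the first claim. For the second, take $\tau=\ell-C/\ell$. Then $w(y)\le C/\ell$, and we apply (2.1) to $w$ and to $(w,\nabla w)$. ∎

For $y\in\Sigma$, let $\rho_0(y)$ be the largest radius of two balls tangent at $y$, one in $\{u>0\}$ and one in $\{u<0\}$. It is zero if there are no such balls. The *regularity scale* is
$$r(x)=1+\inf_{y\in\Sigma}\big(\rho_0(y)+|x-y|\big).$$
If $r\equiv\infty$, then $u$ is constant or a planar layer by Lemma 2.1, and both theorems are clear. So we assume $r$ finite. It is 1-Lipschitz. We fix a smooth $\hat r\in[r,2r]$ with $|D^j\hat r|\le C_jr^{1-j}$. By (ii) and compactness, for each $\ell$ there are $T,c>0$ such that
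$$r(x)\le\ell\quad\Longrightarrow\quad\iint_{B_T(x)\times B_T(x)}(|p||\tilde p|-p\cdot\tilde p)\ge c.\tag{2.4}$$

Fix $\ell_0$ large and put
$$\Sigma_*=\Sigma\cap\{r>\ell_0\},\qquad\sigma=\mathcal H^m|_{\Sigma_*}+\mathcal L^n|_{\{r\le2\ell_0\}},\qquad N(R)=R^{-m}\sup_x\sigma(B_R(x)).$$
Near a point of $\Sigma_*$, the set $\Sigma$ is a single graph in a ball of radius $cr$. We write $\nu=p/|p|$, $A=-d\nu$ and $H=\operatorname{tr}A$. Integrals without a stated measure on subsets of $\Sigma_*$ are with respect to area. Geometric quantities such as $A$ are set to zero on the Lebesgue part of $\sigma$. By (2.2) and (2.4), for large $R$,
$$\sigma(B_R)\le C\int_{B_{2R}}|p|,\qquad\int_{B_R}|p|\le C\sigma(B_{2R})+CR^{n-\alpha}.\tag{2.5}$$

We write $F=O_*(r^{-b})$ if $F$ and each of its derivatives are $O(r^{\epsilon-b})$ for every $\epsilon>0$. For the functions below, the bound on $F$ implies those on its derivatives by interpolation.

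A *flattening sequence* consists of solutions $u_j$ with $0\in\Sigma_j$ and lengths $\ell_j\simeq r_j(0)\to\infty$, with the following properties. A part of $\Sigma_j/\ell_j$ through $0$ converges smoothly to $P_0=\{z_n=0\}$, with $\nu_j(0)=e_n$. On this part, $r_j/\ell_j$ is locally bounded below. Finally, $u_j(\ell_j\,\cdot)\rightharpoonup U$ weakly-$*$. We set
$$c_*=\frac12\iint g'(t)g'(t+z_n)z_1^2K(z)\,dz\,dt.$$

**Proposition 2.2.** *On $\Sigma_*$ we have $|\nabla^jA|\le C_jr^{-1-j}$ and $|\nabla^jH|\le C_jr^{-\alpha-j}$. For $|t|\le cr(y)$, the function $\varphi=u(y+t\nu(y))-g(t)$ satisfies $\nabla_y^j\varphi=O_*(r^{-1-j})$. Along a flattening sequence,*
$$c_*\ell_j^\alpha H_j(0)\to2\int(U-\operatorname{sgn}z_n)K_\infty.\tag{2.6}$$

*Proof. Step 1: the model operator.* Let $\mathcal L=L+W''(g(x_n))$. Bounded solutions of $\mathcal Lw=0$ are multiples of $g'$. Indeed, $|\partial_iw|\le Cg'$ by (2.2). If $\sup\partial_iw/g'>0$ for some $i<n$, the supremum is approached at bounded $x_n$. By the strong maximum principle, a limit of translates then has $\partial_iw=cg'$ with $c>0$, and is unbounded. So $w=w(x_n)$, and the same argument applied to $w/g'$ proves the claim.

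For $f$ on $\mathbb R^m$ with bounded Hessian, Green's formula gives
$$-\mathcal L(fg')=\int(f(x'+z')-f(x'))g'(x_n+z_n)K(z)\,dz=\mathcal M\Delta f.$$
Here $\mathcal M$ is convolution in $x'$ with a nonnegative kernel depending on $x_n$. Its mass outside $\{|z'|<\ell\}$ is $O((1+\ell)^{1-\alpha})$, and $\int g'\mathcal M1\,dx_n=c_*$. We claim that smooth bounded $v(x)$ and $\xi(x')$, with bounded derivatives and $v(\cdot,0)=0$, satisfy
$$\|v\|_{C^2}+\|\xi\|_\infty\le C\|\mathcal Lv+\mathcal M\xi\|_{C^3}.\tag{2.7}$$

Suppose that along a sequence the left side is 1 and $F=\mathcal Lv+\mathcal M\xi\to0$. The function $w=\Delta_{x'}v-\xi g'$ solves $\mathcal Lw=\Delta_{x'}F$, and $\xi=-w(\cdot,0)/g'(0)$. This gives compactness of $w$, then of $\xi$, then of $v$ in $C^2_{\rm loc}$.

In any limit of horizontal translates, $w$ is a multiple of $g'$. Hence $\xi$ is constant and $v=v(x_n)$. Testing with $g'$ gives $\xi=0$, and then $v=0$. Limits of translates with $|x_n|\to\infty$ solve $(L+W''(1))v=0$ and vanish too. This contradiction proves (2.7).

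*Step 2: derivatives, up to a small loss.* Fix a point of $\Sigma$ with $r$ large, and write $\Sigma$ as the graph of $h$ over its tangent plane. Use the coordinates $X=(x',t)$ given by $\Psi(X)=(x',h(x'))+t\nu$, and let $\partial$ denote derivatives in $x'$. We show by induction that $\Phi=(\varphi,D^2h)$ satisfies $\partial^k\Phi=O_*(r^{-1-k})$.

The case $k=0$ follows from Lemma 2.1. Let $k\ge1$. The induction hypothesis gives $\partial^k\Phi=O_*(r^{-b})$ with $b=k$. It suffices to improve any $b\in[k,k+1]$ to $b'=\min\{b+\gamma,k+1\}$, for a fixed $\gamma=\gamma(k)>0$.

Put $\ell=r^{(1+k)/(\alpha+k)}$. For $|t|\ge\ell$, (2.3) and the chain rule give $\partial^k\varphi=O_*(r^{-1-k})$. For $|X|\le2\ell$, the equation reads
$$\int(\varphi(X)-\varphi(X+Z))\mathcal K+W'(g+\varphi)-W'(g)+\int(g(t)-g(t+Z_n))(\mathcal K-\mathcal K_0)=\mathcal R.$$
The kernel $\mathcal K$ is $K(\Psi(X+Z)-\Psi(X))\det D\Psi(X+Z)$, cut off at scale $r$. Also $\mathcal K_0=K(BZ)\det B$ with $B=D\Psi(x',0)$. The far field satisfies $\partial^k\mathcal R=O_*(r^{-\alpha-k})$.

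Where the cutoff equals 1, Taylor's formula writes $\mathcal K-\mathcal K_0$ as an average of $D^2h$ over $[x',x'+Z']$. The coefficients have size $(|t|+|Z|)K(Z)$ and depend smoothly on $Dh$, $tD^2h$ and $Z\otimes D^2h$. Their contribution is bounded because
$$\int_{|Z|\ge1}|g(t)-g(t+Z_n)|(|t|+|Z|)K\le C.$$
For $|Z|\le1$ we use the principal value and the derivative bounds included in $O_*$.

Apply $\partial^k$, and put $v=\partial^k\varphi$ and $f=\partial^kh$, both cut off at scale $r$. Terms in which the $k$ derivatives do not all fall on one factor $\Phi$ are $O_*(r^{-1-k})$, by induction. In the other terms, freeze the coefficients at $h=0$ and $\varphi=0$. This costs $O_*(r^{-b}(\ell/r+r^{1-\alpha}))$.

What remains is the linearization of the equation for $u=g(\text{signed distance})+\varphi$, namely $\mathcal Lv+\mathcal M\Delta f$. Cutting off $v$ and $\Delta f$ at scale $\ell$ costs a further $O_*(r^{-b}\ell^{1-\alpha})$. So (2.7) shows that $v$ and $\Delta f$ are $O_*(r^{-b'})$ at $x'=0$, $|t|\le\ell$.

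The base point was arbitrary, and changes of chart only produce terms $O_*(r^{-1-k})$. Thus $\partial^k\varphi$ and $\partial^kH$ are $O_*(r^{-b'})$ throughout the chart. The interior $W^{2,q}$ estimate at scale $r$, with $q$ large, gives $D^2f=O_*(r^{-b'})$.

*Step 3: the mean curvature.* Center the coordinates at $x\in\Sigma$, with $\nu(x)=e_n$, and let $d$ be the signed distance to $\Sigma$. Let $\zeta(y)$ and $\chi(t)$ be cutoffs at scales $cr$ and $cr/10$. Put $K_1(y)=\int g'\chi K(y-te_n)\,dt$.

By Step 2, replacing $(\zeta\varphi)(y)$ by $(\zeta\varphi)(y_ne_n)$ changes $L(\zeta\varphi)(te_n)$ by $O_*(r^{-1-\alpha/2})$. Test the equation at $te_n$ with $g'\chi$ and use $\mathcal Lg'=0$. We obtain
$$I+II:=\int\zeta\,(g(y_n)-g(d))K_1+\int(1-\zeta)(g(y_n)-u)K_1=O_*(r^{-1-\alpha/2}).$$

In $I$, write $g(y_n)-g(d)=(y_n-d)\int_0^1g'(y_n-\theta(y_n-d))\,d\theta$, and take the argument of $g'$ as the new vertical variable. Let $\mathfrak m=\sup(|D^3d|+|D^2d|^2)$. Since $y_n-d=\frac12A(y',y')+O(\mathfrak m|y'|^2|y|)$, we find
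$$I=c_*H+O(\mathfrak m\,r^{2-\alpha}+|A|r^{1-\alpha}).$$
Also $|II|\le Cr^{-\alpha}$. This proves (2.6), and shows that $H=O_*(r^{-\alpha})$. By interpolation $\nabla^jH=O_*(r^{-\alpha-j})$, and Schauder estimates give the stated bounds for $A$.

Finally, let $x$ vary. In $II$, each derivative falls on the kernel and gains $r^{-1}$. After the change of variables, the same is true for $I-c_*H$, whose integrand depends on $x$ only through $d$. By interpolation, $|\nabla^j(I+II)|\le C_jr^{-\alpha-j}$. The bounds for $H$ follow. ∎

## 3. Consequences of stability

Let $\Phi\ge0$ be convex and 1-homogeneous, and put $v=\Phi(p)$. Since $Lp+W''(u)p=0$, the function $v$ is a subsolution of the linearized equation, and
$$Q_u(v\eta)=\frac12\iint v\tilde v(\eta-\tilde\eta)^2K-\int v\eta^2\int\big(\Phi(\tilde p)-D\Phi(p)\cdot\tilde p\big)K.$$
This follows by truncating $K$ near $0$ and using monotone convergence. Put $\mathcal D(x)=\int(|\tilde p|-\nu(x)\cdot\tilde p)K$. For $v=|p|$ we get a nonlocal Sternberg–Zumbrun inequality [SZ],
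$$\int|p|\mathcal D\eta^2\le\frac12\iint|p||\tilde p|(\eta-\tilde\eta)^2K.\tag{3.1}$$
For $v_k=(k|p|-p_n)_+$, with $0<k<1$, we get
$$k\int v_k\mathcal D\eta^2\le\frac12\iint v_k\tilde v_k(\eta-\tilde\eta)^2K.\tag{3.2}$$
If $e\perp p(x)$ is a unit vector, then $(e\cdot\tilde p)^2\le2|\tilde p|(|\tilde p|-\nu(x)\cdot\tilde p)$. Applying (2.1) to $\partial_eu$ gives
$$|\partial_ep(x)|^2\le C\mathcal D(x).\tag{3.3}$$

The first estimate refines the method of [CSV].

**Lemma 3.1.** *For $R\ge1$ we have $N(R)\le CR^{1-\beta}$ and $\int|\tilde p|\min\{1,|z|^2/R^2\}K\le CR^{-2}$.*

*Proof.* Let $a(R)=R^{-n}\sup_x\int_{B_R(x)}|p|$. Suppose that $a(R)\le CR^{-b}$ for all $R\ge1$, with $b\ge0$ and $b\ne2-\alpha$. Then the integral in the statement is at most $CR^{-b_1}$, where $b_1=\min\{2,\alpha+b\}$.

On a cube of side $\ell$ we have $|\int p|\le C\ell^{n-1}$. So the double integral of $|p||\tilde p|-p\cdot\tilde p$ over the cube is at least $(\int|p|)^2-C\ell^{2n-2}$. Summing over cubes in (3.1) gives
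$$\ell^{-\alpha}(ca^2-C\ell^{-2})\le CaR^{-b_1}\qquad\text{for }\ell\le R.$$
Taking $\ell=C/a$ yields $a\le CR^{-b_1/(1+\alpha)}$. Starting from $b=0$, after finitely many steps $b_1=2$. We conclude by (2.5). ∎

Next comes an $\epsilon$-regularity result. The iteration on the tilt is modeled on that of Bellettini [Be].

**Proposition 3.2.** *There is $c_2>0$ with the following property. Let $u_j$ be stable solutions and $\ell_j\to\infty$. Suppose that for every $k<1$,*
$$\sigma_j\big(B_{\ell_j}\cap\{\nu_n<k\text{ or }r\le1/(1-k)\}\big)=o(\ell_j^m).$$
*Then $r_j(0)\ge c_2\ell_j$ for large $j$.*

*Proof.* For $k\in[1/2,1)$, set $S_k=\mathcal T\cap\{v_k>0\}$ and
$$\tau(k,\ell)=\ell^{-m}|S_k\cap B_\ell|+\ell\int_{S_k\setminus B_\ell}|x|^{-n-\alpha}.$$
By (2.2), $\int_{B_{\ell/2}}v_k\le C\ell^m\tau$. Let $\eta$ be a cutoff between $B_{\ell/4}$ and $B_{\ell/2}$. By (3.2) and Lemma 3.1,
$$\int v_k(\mathcal D\eta^2+|\nabla\eta|^2)\le C\ell^{m-2}\tau.$$

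Apply the Michael–Simon inequality [MS] on each level set of $u$ to $f=\eta\min\{1,(v_k/(c\delta)-1)_+\}$. On the support of $f$, (3.3) bounds the mean curvature by $C\delta^{-1}\mathcal D^{1/2}$ and the tangential gradient of $v_k$ by $C\mathcal D^{1/2}$. The coarea formula gives
$$\int\Big(\int_{\{u=t\}}f^{\frac{2m}{m-2}}\Big)^{\frac{m-2}m}dt\le C\delta^{-C}\ell^{m-2}\tau.$$

Take a 1-separated subset of $\{v_k\ge3c\delta\}\cap B_{\ell/5}$. A fraction $c\delta^2$ of its points have values of $u$ in one interval of length $c\delta^2$. For $t$ in that interval, each of them contributes area $c\delta^m$ to $\{u=t,\ f=1\}$. So the subset has at most $C\delta^{-C}\ell^m\tau^{m/(m-2)}$ points.

Every $x\in S_{k-\delta}$, with $k-\delta\ge1/2$, is within bounded distance of $\{v_k\ge3c\delta\}$. This is clear if $|p(x)|$ is not small. Otherwise $v_{1/2}\ge c$ somewhere nearby. If not, a limit would have $p_n\ge|p|/2$ and $p_n(x)=0$, so it would be the unstable constant $0$. Therefore, for $\ell$ large,
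$$\tau(k-\delta,\ell/8)\le C\delta^{-C}\tau(k,\ell)^{m/(m-2)}+\tfrac14\tau(k,\ell).$$
Iterate with decrements $\delta/i^2$. If $\tau(k,\ell)$ is small, it halves at each step until the radius is bounded. Hence $\int_{B_1}v_{k-2\delta}\le C\tau(k,\ell)$.

The hypothesis and Proposition 2.2 give $\tau(k,\ell_j/4)\to0$ for each $k$, uniformly for centers in $B_{\ell_j/2}$. By (ii), every limit of translates centered on $\Sigma_j\cap B_{\ell_j/2}$ is $g(x_n)$. Thus $\rho_0\to\infty$ and $\nu\to e_n$ uniformly on this set. In particular, vertical lines meet it at most once.

Suppose $r_j(0)<c_2\ell_j$. Repeatedly moving to a nearby point where $\rho_0$ is halved, we find $y$ with $|y|\le Cc_2\ell_j$, $s:=\rho_0(y)\le c_2\ell_j$, and $\rho_0\ge s/2$ on $\Sigma\cap B_{20s}(y)$. There $\Sigma$ is a single graph of slope $o(1)$. By Proposition 2.2 and interpolation, $|A|=o(1/s)$ in $B_{10s}(y)$. So $\rho_0(y)\ge2s$, a contradiction. ∎

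In particular, for large $\ell$,
$$r(x)\le\ell\quad\Longrightarrow\quad\sigma(B_{C\ell}(x))\ge c\ell^m.\tag{3.4}$$

The last lemma shows that $\rho_0\gg r$ forces strong curvature nearby.

**Lemma 3.3.** *There is $C_3$ with the following property. Let $x\in\Sigma$, $\ell=r(x)\ge C_3$, $M\ge C_3$ and $\rho_0(x)\ge M\ell$. Then, with $B=B_{C_3\ell}(x)$,*
$$\ell^{m-1}\le C_3\int_{\Sigma_*\cap B\cap\{|A|\ge\sqrt M/\ell\}}|A|+C_3\,\sigma(B\cap\{r\le C_3\}).$$

*Proof.* Take counterexamples with $C_3\to\infty$, and rescale so that $x=0$, $\ell=1$ and $\nu(0)=e_n$. Put $\Lambda=10/c_2$. Then $|x_n|\le\theta:=C/M$ on $\Sigma\cap B_{4\Lambda}$. Let $\chi_0$ be a cutoff that vanishes near $\{r\le\ell_0\}$ and equals 1 on $\{r\ge2\ell_0\}$, in the original scale. We have $\int|\nabla\chi_0|=o(1)$.

For small fixed $\epsilon$, set
$$f=\Big(\min\{1-\nu_n^2,5\epsilon\}-2\epsilon-\frac{\epsilon|x|}\Lambda+\frac{\epsilon x_n}{2\theta}-5\epsilon(1-\chi_0)\Big)_+\quad\text{in }B_{4\Lambda}.$$
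It has compact support, on which $|e_n^T|^2\ge\epsilon$. From $\int\operatorname{div}(f^2e_n^T)=0$ we get
$$\theta^{-1}\int f\le C_\epsilon\int f(1+|A|+|\nabla\chi_0|)\le C_\epsilon\sqrt M\int f+o(1).$$
So $\int f=o(\theta)$ and $\int f|A|=o(1)$. Hence $1+|A|$ has integral $o(1)$ over $B_\Lambda\cap\{|\nu_n|\le k\}$, for each $k<1$.

Let $\mathsf n(x')$ be the sum of $\chi_0\,\omega(\nu_n)$ over the points of $\Sigma$ in the slab above $x'$. Here $\omega$ is smooth, equal to 1 on $[-1,-1/2]$ and to 0 on $[-1/4,1]$. The previous bounds give $\int|\nabla\mathsf n|=o(1)$ on $\{|x'|<\Lambda/2\}$. Also $\mathsf n=0$ for $|x'|<c$. By Poincaré's inequality, $\int\mathsf n=o(1)$.

Proposition 3.2 now applies in $B_{\Lambda/2}$. It gives $r(0)\ge5\ell$, which is absurd. ∎

## 4. Stability on the interface

**Proposition 4.1.** *For each $\epsilon\in(0,1)$ there is $\ell_\epsilon$ with the following property. If $f\ge0$ is Lipschitz and compactly supported in $\Sigma\cap\{r\ge\ell_\epsilon\}$, then there is a function $I_f\ge-C_\epsilon r^{-1-\alpha}$ such that*
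$$\int\big((1-\epsilon)|A|^2+I_f\big)f^2\le(1+\epsilon)\int|\nabla f|^2.\tag{4.1}$$
*Along a flattening sequence with $f_j/f_j(0)\to1$ locally in measure on $P_0$,*
$$\liminf c_*\ell_j^{1+\alpha}I_{f_j}(0)\ge2\int|U-\operatorname{sgn}z_n|\,|\partial_nK_\infty|.\tag{4.2}$$
*Suppose also that another part of $\Sigma_j/\ell_j$ converges in the same way to $P_1=\{z_n=1\}$, with $\liminf f_j/f_j(0)\ge1$ on it. Then $4\int_{P_1}K_\infty$ may be added to the right side of (4.2).*

*Proof.* At $x=y+t\nu(y)$, set $\eta=f(y)\chi(t/\hat r(y)^{3/4})$, with $\chi$ a standard cutoff. Let $\Theta=\chi(|z|/(\tau(\hat r(x)+\hat r(\tilde x))))$, with $\tau$ small. Then $0\le Q_u(\eta|p|)=T_1-T_2-T_3$, where
$$T_1=\tfrac12\iint(\eta-\tilde\eta)^2|p||\tilde p|K\Theta,\qquad T_2=\iint\eta^2(|p||\tilde p|-p\cdot\tilde p)K\Theta,$$
$$T_3=\iint(\eta\tilde\eta|p||\tilde p|-\eta^2p\cdot\tilde p)K(1-\Theta).$$
Below, $o(1)$ refers to $r\to\infty$. By (2.3) and Proposition 2.2, $|p|\le\min\{g'(t)+o(1),Cg'(t)\}$.

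In $T_1$, the coordinates $(y,t)$ distort lengths and volumes by $1+O(\tau)$. The variation of $\chi$ costs $C_\epsilon\int r^{-\frac34(1+2\alpha)}f^2$, which is $\int o(r^{-1-\alpha})f^2$. For the variation of $f$, use Cauchy–Schwarz along the geodesic from $y$ to $\tilde y$, and the invariance of Liouville measure. With $\tau$ small and $\ell_\epsilon$ large, this gives
$$T_1\le(1+\epsilon)c_*\int|\nabla f|^2+\int o(r^{-1-\alpha})f^2.$$

The integrand of $T_2$ is nonnegative. Restrict it to $|t|,|z|\le T$, with $T$ large and fixed. There $\nu-\tilde\nu=A(\tilde y-y)+O_*(r^{-2})$. Hence
$$T_2\ge\int\big((1-\epsilon)c_*|A|^2-o(r^{-1-\alpha})\big)f^2.$$

Write $T_3$ as an integral in $y$, and include the two errors above in it. This defines $c_*\int I_ff^2$. Its first part is nonnegative. In its second part, integrate by parts in $\tilde x$ and use $|u|\le1$. This gives $I_f\ge-C_\epsilon r^{-1-\alpha}$.

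Along a flattening sequence, $\Theta$ converges to a cutoff supported where $U=\operatorname{sgn}z_n$. After rescaling, the second part tends to
$$-4\int_{P_0}K_\infty(1-\Theta)+2\int(U-\operatorname{sgn}z_n)\partial_nK_\infty.$$
The last integrand is nonnegative. By Fatou's lemma, the first part contributes at least $4\int_{P_0}K_\infty(1-\Theta)$, plus $4\int_{P_1}K_\infty$ when $P_1$ is present. ∎

## 5. Curvature estimates

With $M$ large and $\delta$ small, to be fixed shortly, define on $\Sigma_*$
$$\kappa=\frac1\rho=\max\Big\{\frac1{\rho_0},\ (1+\delta)\|A\|_{\rm op},\ \frac1{M\hat r}\Big\},\qquad\lambda=\log\rho.$$
Then $r/4\le\rho\le2Mr$. On the Lebesgue part of $\sigma$ we set $\rho=1$. We also put
$$V=|A|^2+r^{-1-\alpha},\qquad\mathcal Q=V^2+|\nabla A|^2.$$

**Proposition 5.1.** *For $0\le a\le3$ and every ball of radius $R\ge1$,*
$$\int_{B_R}r^{-a}(V+|\nabla\lambda|^2)\,d\sigma\le CR^{m-2-a\beta}N(R),\qquad\int_{B_R}\mathcal Q\,d\sigma\le CR^{m-4}N(R).$$

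The proof needs some preparation. Recall that
$$\frac1{\rho_0(x)}=\sup_{y\in\Sigma\setminus\{x\}}\frac{2|\nu(x)\cdot z|}{|z|^2},\qquad z=y-x.$$
Points with $|z|\le c(M,\delta)r$ do not affect the maximum defining $\kappa$. So $\kappa$ is locally a supremum of uniformly smooth functions. It is semiconvex, and $|\nabla\lambda|\le C/r$.

Call $x$ a *contact point* if the first entry of the maximum is strictly the largest. Then the supremum is attained at a *partner* $y=y(x)$, with $|z|\simeq r(x)$. By Lemma 2.1, $r(y)\to\infty$ as $r(x)\to\infty$, and $|A|\le C/r(x)$ on $\Sigma\cap B_3(y)$. Also $\rho(y)\le\rho_0(y)\le\rho(x)$.

Orient the normals at $x$ and $y$ towards the center of the touching ball, and set
$$\mathcal F(x)=-\kappa H(x)-\frac2{\kappa|z|^2}\big(H(y)-H(x)-\nabla H(x)\cdot z\big).$$
Put $\mathcal F=0$ at all other points. Then
$$|\mathcal F|\le C\min\{r(x)^{-2},\ r(x)^{-1}r(y)^{-\alpha}\}.\tag{5.1}$$
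Finally, let $\mathcal W=\{\rho_0\ge Mr\}$.

**Lemma 5.2.** *Let $\delta$ be small depending on $M$. There are $c_1=c_1(M,\delta)>0$, and $C_0$ independent of $M$ and $\delta$, such that where $r$ is large*
$$\Delta\lambda+c_1|\nabla\lambda|^2\le1.01|A|^2+\mathcal F+C_0r^{-2}1_{\mathcal W}$$
*in the sense of distributions.*

*Proof.* By semiconvexity it suffices to argue at points of twice differentiability. If the third entry of the maximum is attained, then $x\in\mathcal W$ and $\log(M\hat r)$ touches $\lambda$ from above. The claim is then clear.

At a contact point we repeat the computation of [An, Br]. The function $Z=\frac12\kappa(x)|z|^2-\nu(x)\cdot z\ge0$ vanishes at $(x,y)$. Let $e_i$ be principal directions at $x$, with curvatures $a_i$. At $y$, use their reflections $\mathcal Re_i$ across $z^\perp$. The first-order condition is
$$\nabla_i\kappa=2(\kappa-a_i)z_i/|z|^2.\tag{5.2}$$
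We also have $Z_{x_iy_i}=-(\kappa-a_i)$, $\Delta_yZ=m\kappa-H(y)$ and
$$\Delta_xZ=\tfrac12|z|^2(\Delta\kappa+|A|^2\kappa-H\kappa^2)-2\nabla\kappa\cdot z+m\kappa-H+\nabla H\cdot z.$$
The inequality $\Delta_xZ+2\sum Z_{x_iy_i}+\Delta_yZ\ge0$ becomes
$$\Delta\lambda+\sum_i\frac{\kappa+a_i}{\kappa-a_i}(\nabla_i\lambda)^2\le|A|^2+\mathcal F.$$
If $\|A\|_{\rm op}\le\kappa/2$, the sum is at least $|\nabla\lambda|^2/3$. Otherwise $|\nabla\lambda|^2\le C|A|^2$. In both cases the claim follows.

It remains to treat $\kappa=(1+\delta)a_1$, where $a_1=\|A\|_{\rm op}$. Extend $e_1$ to a unit field $e$. At $x$, let $\nabla_1e=\nabla^\perp a_1/(2a_1)$ and let the other first derivatives vanish; here $\perp$ means orthogonal to $e_1$. Since $a_1\ge A(e,e)$, Simons' identity gives
$$\Delta a_1\ge-|A|^2a_1+|\nabla^\perp a_1|^2/a_1-Cr^{-2-\alpha}.$$
Along the geodesic in direction $e_1$, for $|t|\le cr$,
$$2\nu\cdot z/|z|^2=a_1+\tfrac13t\,\nabla_1a_1+O(t^2r^{-3})\le(1+\delta)a_1.$$
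Hence $|\nabla_1a_1|^2\le C\delta a_1r^{-3}$. It follows that $\Delta\lambda\le(1+CM^3\delta+o(1))|A|^2$. Here too $|\nabla\lambda|^2\le C|A|^2$, and the claim follows. ∎

**Lemma 5.3.** *For large $\ell$ and any unit ball $B$, the contact points with $r(x)\in[\ell,2\ell]$ and $y(x)\in B$ have area at most $C$.*

*Proof.* Cover these points by boundedly many charts of radius $c\ell$. The vector $\mathcal N(x,y)=\nu(x)-2(\nu(x)\cdot z)z/|z|^2$ is a unit normal at $y$ when $y=y(x)$. So two such points in one chart satisfy
$$|\mathcal N(x_1,y_1)-\mathcal N(x_2,y_1)|\le C/\ell.$$
On the other hand, $\partial_{x_i}\mathcal N=(\kappa-a_i)\mathcal Re_i$ with $\kappa-a_i\ge\delta\kappa/2$, and $|D^2\mathcal N|\le C\ell^{-2}$. Hence $|x_1-x_2|\le C$. ∎

We use the weights
$$\zeta=e^{-|x-x_0|/R},\qquad\psi=\min\{1,\ell_1/\rho\}^a\zeta^2,\qquad b=\int_{\{r\le\ell_*\}}\zeta^2\,d\sigma,$$
where $0\le a\le3$, $\ell_1\ge1$ is arbitrary, and $\ell_*$ is a large constant.

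Sum Lemma 3.3 over dyadic values of $r$. Where $|A|\ge\sqrt M/\ell$ we have $\rho\le C\ell/\sqrt M$, so the weight there is not smaller. Also $\sum_{\ell\ge\sqrt M/|A|}|A|/\ell\le2|A|^2/\sqrt M$. Therefore
$$\int_{\mathcal W\cap\{\ell_*\le r\le R\}}r^{-2}\psi\le\frac C{\sqrt M}\int|A|^2\psi+Cb,\tag{5.3}$$
with $C$ independent of $M$. We now fix $M$ so that $C_0C/\sqrt M\le0.01$, and then we fix $\delta$.

For $\Lambda\ge2$, define
$$E_\Lambda(x)=r(x)^{2-m}\int_{\Sigma_*\cap B_{\Lambda r(x)}(x)\cap\{r\ge r(x)/\Lambda\}}(|A|^2+|\nabla\lambda|^2),$$
increased by 1 if $B_{r(x)/2}(x)$ meets $\mathcal W$. By Fubini's theorem and the argument for (5.3), if $\ell_*$ is large depending on $\Lambda$,
$$\int_{\Sigma\cap\{\ell_*\le r\le R\}}r^{-2}E_\Lambda\psi\le C_\Lambda\int(|A|^2+|\nabla\lambda|^2)\psi+C_\Lambda b.\tag{5.4}$$

We say that $x$ is *$\Lambda$-flat* if $r(x)\ge\Lambda^2$ and $E_\Lambda(x)\le1/\Lambda$. Consider $\Lambda_j$-flat points $x_j$, with $\Lambda_j\to\infty$, and rescale by $r(x_j)$. A sheet through a point where the rescaled $r$ stays positive converges to a flat piece on which $\rho$ is constant. Since $\rho\simeq r$, the convergence continues along the whole hyperplane. Such hyperplanes are disjoint, hence parallel.

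In particular, we obtain a flattening sequence. The two limit slabs of width $2\rho$ adjacent to $P_0$ contain no limit points of $\Sigma$. All points of $\Sigma\cap B_{cr(x_j)}(x_j)$ are contact points, and in the limit their partners lie on the normal line, at distance $2\rho$.

We now give the

*Proof of Proposition 5.1.* We may assume $R$ large.

*Step 1: the interaction is controlled by stability.* Let $P=\max\{\mathcal F,cr^{-1-\alpha}\}$, with $c$ small and fixed. Let $f=\sqrt\psi$, cut off at a level $r\simeq\ell_\epsilon$. We claim that, given $\epsilon$ and $\theta$, for $\Lambda$ and $R$ large we have $I_f\ge P$ at every $\Lambda$-flat point with $r(x)\le R^\beta$ and $r(y(x))\ge\theta r(x)$.

Argue along a sequence, rescaled by $\ell_j=|z_j|$. The sheets through $x$ and $y$ converge to $P_0$ and $P_1$. Since $\rho(y)\le\rho(x)$ and $r\ll R$, the hypotheses on $f$ in Proposition 4.1 hold. Changing the sign of $u$ if necessary, $U=1$ between the planes. Outside, $U=-1+2v$ with $0\le v\le1$.

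Put $\gamma_0=\int_{\{z_n>1\}}K_\infty$. Then $\int_{P_1}K_\infty=\int_{\{z_n>1\}}|\partial_nK_\infty|=\alpha\gamma_0$. By (2.6) and Proposition 4.1,
$$\lim c_*\ell_j^{1+\alpha}\mathcal F=8\gamma_0-4\int v\,\big(K_\infty(z)+K_\infty(z-e_n)\big),$$
$$\liminf c_*\ell_j^{1+\alpha}I_f\ge8\alpha\gamma_0-4\int_{\{z_n>1\}}v\,|\partial_nK_\infty|\ge4\alpha\gamma_0.$$
For $z_n>1$, let $w=(n+\alpha)z_n/|z|^2$. Since $|z-e_n|^2\le|z|^2-z_n$,
$$|\partial_nK_\infty(z)|=wK_\infty(z)\le e^{w/2}K_\infty(z)\le K_\infty(z-e_n).$$
As $\alpha>1$, the claim follows.

We next show that the integral of $(|\mathcal F|+C_\epsilon r^{-1-\alpha})\psi$ over the remaining points is at most
$$\mathrm{Err}=\epsilon\int(V+|\nabla\lambda|^2)\psi+Cb+CR^{-2}\int\psi.$$

- Points with $r\le\ell_*$ or $r\ge R$ are covered by (5.1).
- Among the others, points with $r(y)<\theta r(x)$ contribute at most $C_\epsilon\theta\int r^{-1-\alpha}\psi$. This follows from (5.1) and Lemma 5.3, summed over dyadic values of $r(x)$. We fix $\theta$ small.
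- At all other points, $|\mathcal F|\le C_\theta r^{-1-\alpha}$. This settles those with $r\ge R^\beta$.
- The points that are not $\Lambda$-flat contribute at most $C\ell_*^{1-\alpha}\int(|A|^2+|\nabla\lambda|^2)\psi+Cb$, by (5.4). We fix $\ell_*$ large.

Let $q=\frac a2\,1_{\{\rho>\ell_1\}}\le\frac32$. Then (4.1) yields
$$\int(|A|^2+P)\psi\le\int q^2|\nabla\lambda|^2\psi+C\,\mathrm{Err}.$$
Testing Lemma 5.2 with $\psi$, cut off in the same way, and using (5.3), we get
$$\int(2q+c_1)|\nabla\lambda|^2\psi\le1.1\int(|A|^2+P)\psi+C\,\mathrm{Err}.$$
Since $1.1q^2\le2q$, we can fix $\epsilon$ small and conclude that
$$\int(V+|\nabla\lambda|^2)\psi\,d\sigma\le Cb+CR^{-2}\int\psi\,d\sigma,\tag{5.5}$$
with $C$ independent of $\ell_1$.

*Step 2: absorbing $b$.* We claim that for $\ell_*\ll\ell\le R$, with $C$ independent of $\ell$,
$$b\le C\int_{\{c\ell\le r\le C\ell\}}|\nabla\lambda|^2\zeta^2+C(\ell^{-1-\alpha}+R^{-2})\int_{\{r\le C\ell\}}\zeta^2\,d\sigma.\tag{5.6}$$
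Extend $\rho$ to a Lipschitz function on $\mathbb R^n$ that is comparable to $r$. Where $r$ is large, take it constant on normal segments of length $cr$. Use (3.1) with $\eta=\chi(\rho/\ell)\zeta$. By (2.4), the left side is at least $cb$.

By Lemma 3.1, the variation of $\zeta$ costs $CR^{-2}\int\eta^2|p|$. For the variation of $\chi(\rho/\ell)$, there are two cases.

- Pairs with $|z|\le c\ell$ that lie in the normal tube are treated as in $T_1$. They give the first term of (5.6).
- The other pairs cost $C\ell^{-1-\alpha}\int_{\{r\le C\ell\}}|p|\zeta^2$. Indeed, (2.3) gives $\int_{B_{c\ell}(x)}|p|\le C\ell^m$ when $r(x)\gtrsim\ell$, and $|p|\le C\ell^{-1-\alpha}$ at distance $c\ell$ from $\Sigma$.

By (2.5) and (3.4), $\int_{\{r\le C\ell\}}|p|\zeta^2\le C\int_{\{r\le C'\ell\}}\zeta^2\,d\sigma$. This proves (5.6).

Add (5.6) over $i$ consecutive dyadic values of $\ell$, and choose $\ell_1$ above all the levels involved. By (5.5),
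$$ib\le Cb+C_iR^{-2}\int\psi\,d\sigma.$$
Fixing $i$ large removes $b$ from (5.5). Now $\psi\simeq r^{-a}\zeta^2$ and $R^{-2}r^{-a}\le\epsilon r^{-a-1-\alpha}+C_\epsilon R^{-2-a\beta}$. This gives the first estimate, with the weight $\zeta^2$.

*Step 3: the fourth moment.* We follow [SSY]. Let $\eta$ be $\zeta$, cut off at a level $r\simeq\ell_\epsilon$. Test the identity $\Delta A=\nabla^2H+HA^2-|A|^2A$ with $A\eta^2$, and use $f=|A|\eta$ in (4.1). The Codazzi equations give
$$|\nabla A|^2\ge(1+1/m)\big|\nabla|A|\big|^2-C|\nabla H|^2.$$
For $\epsilon$ small we obtain
$$\int(|\nabla A|^2+|A|^4)\eta^2\le C\int|A|^2|\nabla\eta|^2+C\int\big(|\nabla H|^2+|H||A|^3+r^{-1-\alpha}|A|^2\big)\eta^2.$$
By Young's inequality and Proposition 2.2,
$$\int\mathcal Q\zeta^2\,d\sigma\le C\int(R^{-4}+r^{-2-2\alpha})\zeta^2\,d\sigma.$$
The first estimate with $a=1+\alpha$ finishes the proof. ∎

## 6. Stacks of sheets

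In this section we prove the density bound.

**Proposition 6.1.** *$N(R)\le C$ for all $R\ge1$.*

Take $R$ large, and choose the origin so that $\sigma(B_R)\ge R^mN(R)/2$. Put
$$\varrho=(R^2+|x|^2)^{1/2},\qquad w=\varrho^{9/4-m}.$$
Let $k$ be a large integer, and let $\epsilon$ be small depending on $k$. Constants written $C$ or $c$ are independent of $k$ and $\epsilon$, while $C'$ may depend on both.

Let $\chi_0$ be as in the proof of Lemma 3.3. For $y\in\Sigma_*$ and a unit vector $e$, set $\chi(y,e)=\chi_0(y)\bar\chi(|e^T|/\epsilon)$. Here $e^T$ is the part of $e$ tangent to $\Sigma$ at $y$, and $\bar\chi$ is a cutoff between $[0,2]$ and $[0,3]$.

A *stack* in direction $e$ is a set of points $y_i=x+t_ie\in\Sigma_*$, with $t_0<\dots<t_k$ and $\chi(y_i,e)>0$. Orient the normals $\nu_i$ so that $\nu_i\cdot e>0$. Put $D=t_k-t_0$ and $\vartheta=\max|\nu_i-\nu_j|\le C\epsilon$. The *weight* of the stack is
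$$\Phi=\Phi_0\,\exp\Big(\Lambda_0\sum_{i<j}|\nu_i-\nu_j|^2\Big)\prod_{i=0}^k\chi(y_i,e)^4,\qquad\Phi_0=\prod_{i=1}^k(D+t_i-t_{i-1})^{-\frac3{2k}}.$$
The constant $\Lambda_0$ is large and independent of $k$. For $\epsilon$ small, the exponential factor lies in $[1,2]$. Since consecutive points of a stack are at distance at least $cr(y_i)$, we have
$$\sum_ir(y_i)\le CD.\tag{6.1}$$

On the set $\mathcal P=\{(x,e):x\in\Sigma,\ r(x)>2\ell_0,\ |e^T|<\epsilon\}$, define
$$F(x,e)=\max\big\{100\varrho(x)^{-3/2},\ \max\{\Phi:\text{ stacks in direction }e\text{ containing }x\}\big\}.$$
A stack attaining this maximum has $D\le\varrho/10$. So $F$ is locally a maximum of finitely many smooth functions. Also $F\le C(r^{-3/2}+\varrho^{-3/2})$.

We differentiate functions on $\mathcal P$ by moving $x$ along geodesics, transporting $e^T$ parallelly and keeping $e\cdot\nu$ fixed. The symbols $\nabla$ and $\Delta$ refer to these derivatives. They preserve the measure $|e\cdot\nu|\,d\mathcal H^m\,de$, and also the function $\omega=(\epsilon-|e^T|)_+^2$. This measure is the product of the invariant measure on lines with the counting measure on each line. Define
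$$\psi(x)=\int F\omega\,|e\cdot\nu|\,de,\qquad\mathcal J(x)=\int\frac{|\nabla F|^2}F\,\omega\,|e\cdot\nu|\,de.$$
Then $|\nabla\psi|^2\le\psi\mathcal J$.

**Lemma 6.2.** *At a point of $\mathcal P$, the weight of any stack containing $x$ satisfies*
$$\Delta\Phi\ge\frac{|\nabla\Phi|^2}\Phi+c_k\frac{\vartheta^2}{D^2}\Phi-Ck^{-4/3}\Phi\sum_iV(y_i)-C'D^{1/2}\sum_i\mathcal Q(y_i).$$

*Proof.* We estimate $\Delta\log\Phi$. Write $A_i,H_i,V_i$ for the values at $y_i$, and $A,H,\nu$ for the values at $x$. Put $\mathfrak a=\max|A_i|$ and $\mathfrak q=\sum(V_i+|\nabla A_i|)$. Let $\chi_{\min}=\min\chi(y_i,e)$, and note that $\Phi\le2D^{-3/2}\chi_{\min}^4$.

Let $\gamma$ be a unit speed geodesic from $x$, so that $y_i=\gamma+t_ie$. The constraint $y_i\in\Sigma$ gives
$$(\nu_i\cdot e)\dot t_i=-\nu_i\cdot(\dot\gamma+t_i\dot e),\qquad(\nu_i\cdot e)\ddot t_i=A_i(\dot y_i,\dot y_i)-\nu_i\cdot(\ddot\gamma+t_i\ddot e+2\dot t_i\dot e).$$
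We have $\dot e=-A\dot\gamma+O(\epsilon\mathfrak a)$ and $\dot e\perp e$. Summing over an orthonormal basis,
$$\sum\ddot\gamma=H\nu,\qquad\nu_i\cdot\sum\ddot e=-|A|^2+O\big(\epsilon(|A|^2+|\nabla H|)\big).$$

Suppose first that $D^2\mathfrak q\ge\epsilon^2$. This always holds if some $r(y_i)\le2\ell_0$. The formulas above give $D^{-2}+|\Delta\log\Phi|\le C'\chi_{\min}^{-2}D^2\mathfrak q^2$. So the last term of the lemma covers everything.

Suppose now that $D^2\mathfrak q<\epsilon^2$. Let $B=\max|\nabla(\nu_i-\nu)|$. Then $|A_i-A|\le CB+C\epsilon\mathfrak a$, where the tangent spaces are identified by projection along $e$. This projection is an isometry up to $O(\epsilon\vartheta)$. Hence
$$\sum A_i(\dot y_i,\dot y_i)=H_i-2t_i\,A_i\!:\!A+O\big(\epsilon(\vartheta\mathfrak a+D\mathfrak a^2)\big).$$
By (6.1) and Proposition 2.2, $|H_i|/D+|\nabla H_i|\le CV_i$. We conclude that
$$|\nabla t_i|\ge\tfrac12|\nu_i-\nu|-C\epsilon D\mathfrak a,$$
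$$\Delta t_i=H_i-H-t_i|A|^2+O(D|A|B)+O\Big(\epsilon\vartheta\mathfrak a+\epsilon D\sum_jV_j\Big).$$

The function $\log\Phi_0$ of $(t_0,\dots,t_k)$ is invariant under translations. It satisfies $\sum t_i\partial_i\log\Phi_0=-3/2$ and $\sum|\partial_i\log\Phi_0|\le C/D$. Its Hessian is at least $c_kD^{-2}\max|\dot t_i-\dot t_j|^2$. Thus
$$\Delta\log\Phi_0\ge3c_k\frac{\vartheta^2}{D^2}+\frac32|A|^2-C|A|B-\frac CD\max|H_i|-C_k\epsilon\Big(\frac{\vartheta^2}{D^2}+\sum V_i\Big),$$
after renaming $c_k$.

The key point is the size of the force term. Let $S=\sum r(y_i)^{-1-\alpha}$. By (6.1) and Jensen's inequality, $1/D\le Ck^{-1}(S/k)^{1/(1+\alpha)}$. Therefore
$$\frac1D\max|H_i|\le Ck^{-1-\frac1{1+\alpha}}S\le Ck^{-4/3}\sum V_i.$$

The exponential factor contributes at least $2\Lambda_0B^2-C'\vartheta\mathfrak q$. For $\Lambda_0$ large, $\frac32|A|^2-C|A|B+2\Lambda_0B^2\ge0$. The cutoffs contribute only if $\vartheta\ge\epsilon$, and then at least $-C'\vartheta\mathfrak q\chi_{\min}^{-2}$. Finally,
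$$C'\Phi\,\vartheta\mathfrak q\,\chi_{\min}^{-2}\le c_k\Phi\,\vartheta^2/D^2+C'D^{1/2}\mathfrak q^2.$$
Taking $\epsilon$ small finishes the proof. ∎

A covering argument gives $N(2^jR)\le C2^jN(R)$. So Proposition 5.1, summed over dyadic annuli, yields
$$\int\Big(\varrho^{1/2}\mathcal Q+\varrho^{-7/2}+r^{-\alpha-1/2}(V+|\nabla\lambda|^2)\Big)w\,d\sigma\le C\,\mathsf e,\qquad\mathsf e:=R^{-5/4}N(R).\tag{6.2}$$
We used that $\beta(\alpha+1/2)\ge3/2$. Proposition 5.1 with $a=3/2$ and Lemma 3.1 also show that $\int(V+\varrho^{-2})\psi w<\infty$, because $\beta>1/2$. This justifies the cutoffs at infinity below.

**Lemma 6.3.** *We have*
$$\int(\mathcal J+\varrho^{-2}\psi)w\le Ck^{-1/3}\int V\psi w+C'\mathsf e.\tag{6.3}$$

*Proof.* Lemma 6.2, applied to a maximizing stack, bounds $\Delta F$ from below in the sense of distributions. Where the first entry in the definition of $F$ is the maximum,
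$$\Delta F-|\nabla F|^2/F\ge-C(\varrho^{-7/2}+\varrho^{1/2}\mathcal Q).$$
Test with $\omega w$, cut off at a bounded level of $r$. The cutoff costs $C'\int\mathcal Qw$. Since $|x^T|\le\varrho$,
$$-\Delta w\ge c\varrho^{-2}w-CH^2w.$$
Moreover $CH^2\le k^{-1/3}V$, except where $r\le C'$. It remains to integrate the last two terms of Lemma 6.2, which we do line by line.

Fix a point $y$ on a line, and a length $\ell$. At most $Ck$ points $x$ of that line have $F(x,e)\in[\ell^{-3/2},2\ell^{-3/2}]$ and a maximizing stack containing $y$. Indeed, they all lie within $C\ell$ of $y$. If there were more, $k+1$ of them would lie in a segment of length $c\ell$, and would form a stack of larger weight.

Sum this bound over dyadic $\ell\le C\varrho$. The term with $\mathcal Q$ then contributes $C'\int\varrho^{1/2}\mathcal Qw$.

For the term with $V$, suppose first that $(y,e)\in\mathcal P$ and $\omega(x,e)\le4\omega(y,e)$. The same stack is admissible at $y$, so $F(x,e)\le F(y,e)$. The dyadic sum of $F(x,e)$ is then at most $CkF(y,e)$. This gives the first term on the right of (6.3).

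If $r(y)\le2\ell_0$, the term is bounded by the one with $\mathcal Q$. If $\omega(x,e)>4\omega(y,e)$, then $\omega(x,e)\le4\vartheta^2$, and so
$$\omega FV(y)\le\frac{c_k}k\,\omega F\frac{\vartheta^2}{D^2}+C'D^{1/2}\mathcal Q(y).$$
This is absorbed by the positive term in Lemma 6.2. We conclude by (6.2). ∎

**Lemma 6.4.** *We have*
$$\int V\psi w\le C\int(\mathcal J+\varrho^{-2}\psi)w+C'\mathsf e.\tag{6.4}$$

*Proof.* Use (4.1), with the parameter $1/2$, for $f=\sqrt{\psi w}$ cut off at a bounded level of $r$. Then $\int|\nabla f|^2$ is bounded by the right side of (6.4). Call a set *negligible* if the integral of $r^{-1-\alpha}\psi w$ over it obeys the same bound. The following sets are negligible.

- The set where $r$ is bounded, by (6.2).
- The set where $r\ge\varrho^\beta$, since there $r^{-1-\alpha}\le\varrho^{-2}$.
- The remaining points that are not $\Lambda$-flat. Indeed, $\psi\le Cr^{-3/2}$ there, and (5.4), Proposition 5.1 and the summation in (6.2) give
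$$\int_{\Sigma\cap\{C\le r\le\varrho^\beta\}}r^{-\alpha-5/2}E_\Lambda w\le C_\Lambda\mathsf e.\tag{6.5}$$
- The $\Lambda$-flat points $x$ with $\int_\Pi(f-f(x))^2\ge T^{-1}r(x)^mf(x)^2$. Here $\Pi$ is the nearly flat disc of radius $Tr(x)$ through $x$, and $\Lambda$ is large depending on $T$. This follows from Poincaré's inequality.

Divide the other points into two sets. We put $x\in\mathcal G$ if some point of $\Sigma\cap B_{cr(x)}(x)$ has a partner $y$ with $r(y)\ge\theta r(x)$. Otherwise we put $x\in\mathcal B$.

For $x\in\mathcal G$, a limit configuration contains a second regular plane. So $U\ne\operatorname{sgn}z_n$ on a slab of width $c\theta$. By (4.2) and compactness, given $\theta$ and $\delta'$, we can choose $T$ and $\Lambda$ so that
$$I_f\ge c_\theta r^{-1-\alpha}\ \text{ on }\mathcal G,\qquad I_f\ge-\delta'r^{-1-\alpha}\ \text{ on }\mathcal B.$$
We will take $\delta'\ll c_\theta$. It then suffices to show that
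$$\int_{\mathcal B}r^{-1-\alpha}\psi w\le C\theta^{1+\alpha}\int r^{-1-\alpha}\psi w+C_\theta\int\mathcal Jw+C'\mathsf e,\tag{6.6}$$
with $C$ independent of $\theta$, and to fix $\theta$ small.

Let $x\in\mathcal B$, $\ell=r(x)$, $E=E_\Lambda(x)+\ell^{-2}$ and $\Pi=\Sigma\cap B_{c\ell}(x)$. By the inequalities of Poincaré and Chebyshev, there is a unit vector $\bar\nu$ such that
$$|\nu-\bar\nu|+\ell|\nabla\lambda|\le C\sqrt E$$
outside a fraction of $\Pi$, which we may take as small as we like by increasing $C$. By (5.2), the partners of these points have normals within $C\sqrt E$ of $\pm\bar\nu$.

By Lemma 5.3, we can choose $c\ell^m$ such partners that are 10-separated, lie on one side of $\Pi$, and come from its central part. Let $Y\subset\Sigma$ be the union of the unit discs around them. Then $r\le2\theta\ell$ on $Y$. Because of the empty touching balls, these discs lie on a Lipschitz graph of small slope over $\bar\nu^\perp$.

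Given $(x_1,e)\in\mathcal P$ with $x_1\in\Pi$, transport $e$ to each $x_2\in\Pi$, and call the result $e_2$. The lines $x_2+\mathbb Re_2$ form an almost parallel family. So for a set of $x_2$ of area at least $c\ell^m$, the line meets $Y$ at a point $y$ whose normal line makes an angle at most $C\sqrt E$ with $\nu(x_2)$.

For such $x_2$, either $\omega(x_2,e_2)\le CE$ or $\omega(x_2,e_2)\le4\omega(y,e_2)$. In the second case $F(x_2,e_2)\le CF(y,e_2)$. Indeed, in a maximizing stack we may replace $x_2$ by $y$, unless $y$ already belongs to it, and by (6.1) this changes $D$ at most by a bounded factor.

Now average over these $x_2$, and compare $\sqrt F(x_1,e)$ with $\sqrt F(x_2,e_2)$ by integrating $\nabla\sqrt F$ along the geodesic. Using the invariant measure on lines, we obtain
$$\int_\Pi\psi\le C\int_Y\psi+C\ell^2\int_{\Sigma\cap B_{2c\ell}(x)}\mathcal J+CE\ell^{m-3/2}.$$
Multiply by $\ell^{-1-\alpha}w$ and average over $x\in\mathcal B$. Since $r\le2\theta\ell$ on $Y$, the first term sums over dyadic $\ell$ to the first term of (6.6). The last one is controlled by (6.5) and by $r^{-\alpha-9/2}\le\mathcal Q$. This proves (6.6). ∎

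We can now give the

*Proof of Proposition 6.1.* Fix $k$ so large that the first term on the right of (6.3) is absorbed by means of (6.4). Then fix $\epsilon$. We get $\int\varrho^{-2}\psi w\le C\mathsf e$. With $N=N(R)$, this gives
$$\int_{B_R}\psi\le CR^{m-3/2}N.\tag{6.7}$$

By Proposition 5.1, the set $\{r\le2\ell_0\}$ carries only a small fraction of $\sigma(B_R)$. So there is a unit vector $e_0$ such that the points of $\Sigma\cap B_R\cap\{r>2\ell_0\}$ with $|e_0^T|<\epsilon/4$ have area at least $cR^mN$.

For $|e-e_0|<\epsilon/4$, cut the lines parallel to $e$ into segments of length $\ell=C_4R/N$. We may assume $\ell\le R$, since otherwise $N\le C_4$. The segments meeting $B_R$ have total measure at most $CR^mN/C_4$.

For $C_4$ large, half of our points therefore lie in segments containing at least $k+1$ of them. At these points $F\ge c\ell^{-3/2}$ and $\omega\ge\epsilon^2/4$. Hence
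$$\int_{B_R}\psi\ge cR^{m-3/2}N^{5/2}.$$
Comparing with (6.7) gives $N\le C$. ∎

## 7. Energy estimates and blow-downs

*Proof of Theorem 1.1.* By (2.5) and Proposition 6.1, $\int_{B_R}|\nabla u|\le CR^m$ in every ball of radius $R\ge1$. By (2.1), applied to $\nabla u$, the same holds for $|D^2u|$. Thus, for $|z|\le R$,
$$\int_{B_{2R}}\Big(|u(x+z)-u(x)|^2+|u(x+z)+u(x-z)-2u(x)|\Big)dx\le CR^m\min\{|z|^2,|z|\}.$$
The right side is integrable against $K$, because $\alpha>1$. Jumps with $|z|>R$ contribute at most $CR^{n-\alpha}\le CR^m$.

This bounds the interaction energy, and also $\int_{B_R}|Lu|$. Finally, $W(u)\le C|W'(u)|+C1_{\mathcal T}$ and $|\mathcal T\cap B_R|\le C\sigma(B_{R+C})$. ∎

*Proof of Theorem 1.2.* By Propositions 5.1 and 6.1, in every ball of radius $R\ge1$,
$$\sigma(B_R)\le CR^m,\qquad\int_{B_R}|A|^4+\sigma(B_R\cap\{r\le\ell\})\le C_\ell R^{m-4},\qquad\int_{B_R}|H|\le CR^{m-\alpha\beta}.$$
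The last bound follows from $|H|\le CV^{\alpha/(1+\alpha)}$ and Hölder's inequality.

By the coarea formula, for some $t\in(0,1)$ the hypersurface $S=\Sigma\cap\{\chi_0>t\}$ satisfies $\mathcal H^{m-1}(\partial S\cap B_R)\le CR^{m-3}$ for all $R\ge1$. Since $\alpha\beta>1$, the monotonicity formula shows that $R^{-m}\mathcal H^m(S\cap B_R)$ converges. By Allard's compactness theorem [Al], a subsequence of $S/R_j$ converges to a stationary integral varifold $\mathbf C$, which is a cone. By (3.4) and the regularity of $\Sigma$ at scale $r$, the sets $\Sigma/R_j$ converge to its support in Hausdorff distance.

Apply (3.1) with $\eta(x/R_j)$, where $\eta\in C_c^\infty(\mathbb R^n)$, and divide by $c_*R_j^{m-2}$. Bound the left side from below as we did $T_2$. On the right side, Theorem 1.1 shows that pairs with $|z|\ge T$ contribute $o(1)$ as $T\to\infty$, uniformly in $j$. For the other pairs, use Taylor's formula and Proposition 2.2. By the lower semicontinuity of curvature [H],
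$$\int|A|^2\eta^2\,d\|\mathbf C\|\le\int\big(|\nabla^T\eta|^2+C|\nabla^\perp\eta|^2\big)\,d\|\mathbf C\|.$$
Taking $\eta$ constant along normals shows that the regular part of $\mathbf C$ is stable.

We use the following theorem of Wickramasekera [W]. Consider a stationary integral $m$-varifold in $\mathbb R^{m+1}$ with stable regular part. Suppose that none of its tangent cones is supported on three or more half-hyperplanes with a common boundary. Then it is smooth and embedded outside a closed set of dimension at most $m-7$, which is empty if $m\le6$.

We exclude such tangent cones by slicing, as in [TW]. Suppose that one exists, with axis $\{0\}\times\mathbb R^{n-2}$. It is itself a limit of translated blow-downs $S_j$ of $S$. Choose two of its half-hyperplanes that do not lie in one hyperplane.

For each of them, take a smooth bump function of $(x,\nu\otimes\nu)$, concentrated near a point of its cross-section and near its normal line. Integrate this function over the slice $S_j\cap(\mathbb R^2\times\{z\})$. The result is bounded in $BV$ as a function of $z$, because $\int|A|$ and the measure of $\partial S_j$ are locally bounded. So it converges in $L^1_{\rm loc}$ to a positive constant.

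Hence we can choose $z_j$ such that, in a fixed large disc, the slice has the following properties.

- It is a smooth embedded curve that avoids $\{r\le2\ell_0\}$.
- It passes near both chosen points, with almost the right normals.
- The integral of $|A|^4$ along it is bounded, and the component of $\nu$ along the axis tends to zero in $L^2$.

The arcs through the two points then have uniform $C^{1,3/4}$ bounds, and they continue to the boundary of the disc. Their limits are $C^1$ curves contained in a finite union of rays. So they are two distinct lines through the origin. For large $j$ the arcs must cross, which contradicts embeddedness.

Thus [W] applies. If dummy variables were added, the support of $\mathbf C$ is a product, and the dimension bound passes to the original factor. ∎
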